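\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfP}{\mathfrak{P}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcL}{\mathcal{L}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
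\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Exact Swan exponents over dyadic fields]{An exact formula for symmetric square, exterior square and Asai Swan exponents over dyadic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be an irreducible representation of the Weil group of a local field of residue characteristic $2$.
We determine the Swan exponents of $\Sym^{2}\rho$ and $\wedge^{2}\rho$ exactly, as well as those of the Asai representations for a wildly ramified quadratic extension.
Over a $2$-adic field, the answer is read off from the simple character of the supercuspidal representation attached to $\rho$.
It contains a term which is absent in odd residue characteristic: the total length of the levels at which the truncated simple character is self-dual but not distinguished.
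This completes the computation of adjoint Swan exponents for classical groups, and the positivity of the new term gives an inequality conjectured by Henniart and Oi.
The proof rests on an identity which recovers $\Sw(\wedge^{2}\rho)$ from the least value of $\Sw(\rho\otimes\tau)$ over symplectic $\tau$ of dimension $2\dim(\rho)-2$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $F$ be a non-Archimedean local field with residue characteristic $p$ and Weil group $W_{F}$, and let $\rho$ be an irreducible $n$-dimensional representation of $W_{F}$.
The local Langlands correspondence attaches to $\rho$ a supercuspidal representation of $\GL_{n}(F)$, which contains a simple character $\theta$ in the sense of Bushnell--Kutzko \cite{BK93}.
For a tensor operation $R$, the Swan exponent $\Sw(R\circ\rho)$ depends only on $n$ and $\theta$, and one would like a formula for it.
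The quadratic operations are of particular importance, since they give the adjoint representations for all classical groups.

Here is what is known.
Tensor products were treated for every $p$ by Bushnell--Henniart--Kutzko \cite{BHK98}.
Their formula gives the sum $\Sw(\Sym^{2}\rho)+\Sw(\wedge^{2}\rho)$, so it remains to find the difference.
For odd $p$, this was done by Anandavardhanan--Mondal, who also treated the Asai representation (\cite{AM15,AM16}).
For $p=2$, Henniart--Oi obtained bounds.

\begin{thm}[{\cite[Theorem 1.2]{AM16}, \cite[Theorem 2.6]{HO24}}]
The difference $\Sw(\Sym^{2}\rho)-\Sw(\wedge^{2}\rho)$ equals $\Sw(\rho)$ if $p\neq2$, and lies between $0$ and $2\Sw(\rho)$ if $p=2$.
\end{thm}

Henniart and Oi conjectured that the upper bound can be lowered to $\Sw(\rho)$, and they proved this in several cases, including $n=2$.
Their examples show that the difference is not a function of $n$ and $\Sw(\rho)$.
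As far as we know, no formula for it has been proposed when $p=2$.

The purpose of this paper is to prove such a formula.
Let $F$ be a finite extension of $\Q_{2}$, and put $\varsigma:=\Sw(\rho)/n$.
For an irrational number $0<x<\varsigma$, restrict $\theta$ to the elements of depth greater than $x$, and transfer the result to a general linear group of the least possible size $d=d(x)$.
This gives a character $\theta_{x}$ of a compact open subgroup $H_{x}$ of $\GL_{d}(F)$ (see Section \ref{subsec:truncation}).
There is a number $\delta\in[0,\varsigma]$ such that $\theta_{x}$ is conjugate to $\theta_{x}^{-1}$ exactly when $x>\delta$.
These are the data which enter the Bushnell--Henniart--Kutzko formula for $\Sw(\rho\otimes\rho)$.

We need one more invariant.
Call $x\in(\delta,\varsigma)$ \textit{obstructed} if there is no conjugate $M$ of $\GL_{d/2}(F)\times\GL_{d/2}(F)$ such that $\theta_{x}$ is trivial on $H_{x}\cap M$; this is automatic when $d$ is odd.
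The obstructed $x$ fill out finitely many intervals, and we write $o(\rho)$ for their total length.

\begin{thm}[Theorem \ref{thm:main}, Proposition \ref{prop:criterion}]\label{thm:intro-main}
For every irreducible $n$-dimensional representation $\rho$ of $W_{F}$, we have
\[
\Sw(\Sym^{2}\rho)-\Sw(\wedge^{2}\rho)=\Sw(\rho)-n\cdot o(\rho).
\]
Consequently,
\begin{align*}
\Sw(\Sym^{2}\rho)&=\frac{n+1}{2}\Sw(\rho)-\frac{n^{2}}{2}\int_{\delta}^{\varsigma}\frac{dx}{d(x)}-\frac{n}{2}\,o(\rho),\\
\Sw(\wedge^{2}\rho)&=\frac{n-1}{2}\Sw(\rho)-\frac{n^{2}}{2}\int_{\delta}^{\varsigma}\frac{dx}{d(x)}+\frac{n}{2}\,o(\rho).
\end{align*}
\end{thm}

Next let $K/F$ be a quadratic extension with non-trivial automorphism $c$, and let $\rho$ be an irreducible $n$-dimensional representation of $W_{K}$.
The sum of the Swan exponents of the two Asai representations $\As^{\pm}\rho$ is again given by \cite{BHK98}, and the two are equal if $K/F$ is unramified.
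If $K/F$ is ramified, we define $o(\rho)$ as above, with $(\theta_{x}\circ c)^{-1}$ in place of $\theta_{x}^{-1}$ and with $M$ a conjugate of $\GL_{d}(F)$ in $\GL_{d}(K)$.

\begin{thm}[Theorem \ref{thm:main}, Proposition \ref{prop:criterion}]\label{thm:intro-Asai}
Suppose that $K/F$ is ramified, with quadratic character $\omega_{K/F}$.
Then we have
\[
\Sw(\As^{-}\rho)-\Sw(\As^{+}\rho)=n\cdot\bigl(\Sw(\omega_{K/F})-o(\rho)\bigr).
\]
\end{thm}

Both theorems also hold in characteristic $2$, provided that $o(\rho)$ is defined on the Galois side (Definition \ref{defn:obstructed}).
Since $o(\rho)\geq0$, the conjecture of Henniart--Oi follows, together with a description of its equality case (Corollary \ref{cor:HO}).

The proofs are based on the following identity.

\begin{thm}[Theorem \ref{thm:minimum}]\label{thm:intro-min}
Let $F$ be any non-Archimedean local field and $\rho$ an irreducible $n$-dimensional representation of $W_{F}$.
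As $\tau$ runs over the symplectic representations of $W_{F}$ of dimension $2n-2$, we have
\[
\min_{\tau}\Sw(\rho\otimes\tau)=\Sw(\rho\otimes\rho^{\vee})+2\Sw(\wedge^{2}\rho).
\]
\end{thm}

To prove it, we regard the Rankin--Selberg functional equations for $\GL_{n}\times\GL_{n-1}$ and for $\GL_{n}\times\SO_{2n-1}$ as operators between Gelfand--Graev representations, and we compare the orders of these operators at $q^{-s}=0$.
(Treating zeta integrals as Laurent series goes back to \cite{JPSS83}.)
We then evaluate the minimum by means of the ultrametric of Bushnell--Henniart \cite{BH17}.
In this way we avoid any analysis of self-dual simple strata, which is the usual obstacle when $p=2$.

Section \ref{sec:LLC} concerns the explicit local Langlands correspondence, which was the motivation of \cite{HO24}.
When $\Sw(\rho)$ is prime to the even integer $n$, we compute $\Sw(\wedge^{2}\rho)$ in closed form and determine which simple characters occur in representations with symplectic parameter.
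We also record the resulting expression for the wild part of the formal degrees of dyadic classical groups.

\medbreak
\noindent{\bfseries Notation.}\quad
Representations of Weil groups are complex, smooth, semisimple and finite-dimensional.
For a local field $K$, we write $v_{K}$ for the normalized valuation, $U_{K}^{i}$ for the higher unit groups, and $W_{K}^{u}$ for the upper ramification subgroups.
The residue field of $F$ has $q$ elements.
Compact induction is denoted by $\ind$.
For simple strata and simple characters, we follow \cite{BK93}.

\section{Swan exponents and simple characters}

\subsection{Polarized representations}\label{subsec:polarized}
We treat two cases at once.
The prime $p$ is arbitrary until Section \ref{subsec:proof}.
\begin{itemize}
\item[(S)]
We put $K=F$, $c=1$, $\kappa=2$, $w=0$, $R^{+}=\wedge^{2}$ and $R^{-}=\Sym^{2}$.
A representation of $W_{K}$ is called \textit{polarized} if it is symplectic.
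\item[(U)]
We let $K/F$ be a ramified separable quadratic extension with non-trivial automorphism $c$.
We put $\kappa=1$ and $w=\Sw(\omega_{K/F})$.
We let $R^{+}=\As^{+}$ be tensor induction from $W_{K}$ to $W_{F}$, and put $R^{-}=\As^{-}=\As^{+}\otimes\,\omega_{K/F}$.
A representation of $W_{K}$ is called \textit{polarized} if it is conjugate-orthogonal (\cite[Section 3]{GGP12}).
\end{itemize}
Put $\tau^{*}:=(\tau^{c})^{\vee}$.
The polarized representations are exactly the direct sums of irreducible polarized representations and of representations $\tau\oplus\tau^{*}$ (\cite[Section 4]{GGP12}).
The dual of a polarized representation is polarized.

For any $n$-dimensional representation $\rho$ of $W_{K}$, we have $R^{+}\rho\oplus R^{-}\rho\cong\Ind_{K/F}(\rho\otimes\rho^{c})$.
The induction formula for Swan exponents gives
\begin{equation}\label{eq:sum}
\Sw(R^{+}\rho)+\Sw(R^{-}\rho)=\Sw(\rho\otimes\rho^{c})+n^{2}w.
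\end{equation}
The quantity to be computed is
\begin{equation}\label{eq:Delta}
\Delta(\rho):=\Sw(R^{+}\rho)-\Sw(R^{-}\rho)+(\kappa-1)\Sw(\rho)+nw.
\end{equation}
It is additive in $\rho$, because $R^{+}(\rho_{1}\oplus\rho_{2})$ and $R^{-}(\rho_{1}\oplus\rho_{2})$ have the same cross term $\Ind_{K/F}(\rho_{1}\otimes\rho_{2}^{c})$.

\subsection{Truncations and the conductor formula}\label{subsec:truncation}
From now on, $\rho$ is an irreducible $n$-dimensional representation of $W_{K}$, unless stated otherwise.
Let $\pi$ be the corresponding supercuspidal representation of $\GL_{n}(K)$, and let $\varsigma=\Sw(\rho)/n$ be the slope of $\rho$.
A \textit{level} is a positive irrational number; this convention merely avoids the jumps of the filtrations.

Suppose that $x<\varsigma$ is a level.
Let $\theta\in\mcC(\mfa,0,\beta)$ be a simple character contained in $\pi$, attached to a simple stratum $[\mfa,m,0,\beta]$.
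Put $t:=\lfloor e_{\mfa}x\rfloor$, where $e_{\mfa}$ is the period of $\mfa$, and choose a simple stratum $[\mfa,m,t,\gamma]$ equivalent to $[\mfa,m,t,\beta]$.
The restriction of $\theta$ to $H^{t+1}(\beta,\mfa)$ belongs to $\mcC(\mfa,t,\gamma)$.
We put $d(x):=[K[\gamma]:K]$, and let $\theta_{x}$ be the transfer (\cite[3.6]{BK93}) of this restriction to $\Aut_{K}(K[\gamma])\cong\GL_{d(x)}(K)$.
It is a character of a compact open subgroup $H_{x}$, well defined up to conjugacy.
For $x>\varsigma$, we put $d(x):=1$ and let $\theta_{x}$ be the trivial character of $U_{K}^{\lceil x\rceil}$.
By \cite[(2.4.1)]{BK93}, we have $d(y)\mid d(x)\mid n$ whenever $x<y$.

Let $B_{x}=B_{x}(\rho)$ be the set of irreducible representations of $W_{K}$ which give the same $d(x)$ as $\rho$ and, up to conjugacy, the same $\theta_{x}$.
This amounts to saying that the truncated simple characters are endo-equivalent (\cite[Section 8]{BH96}, \cite[(3.5.11)]{BK93}).
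Thus
\[
B_{x}=\{\tau\mid\A(\rho,\tau)<x\},
\]
where $\A$ is the $\Q$-valued ultrametric of \cite[5.1]{BH17}, pulled back from endo-classes to representations.
The dimension of every member of $B_{x}$ is divisible by $d(x)$, and there are members of dimension $d(x)$ (see Lemma \ref{lem:ball}).
If $x<\varsigma$, all members have slope $\varsigma$.

\begin{thm}[{\cite[6.5]{BHK98}; see \cite[Proposition B and (4.4.1)]{BH17}}]\label{thm:BHK}
Let $\Phi$ be the continuous piecewise linear function on $[0,\infty)$ with $\Phi(x)=x$ for $x\geq\varsigma$ and $\Phi'(x)=1/d(x)$ at every level $x$.
For irreducible $\tau$, we have
\[
\Sw(\rho\otimes\tau^{\vee})=n\dim(\tau)\,\Phi(\A(\rho,\tau)).
\]
\end{thm}

For any representation $\tau$ of $W_{K}$, let $k_{x}(\tau)\in\Z_{\geq0}$ be the total dimension of the irreducible constituents of $\tau$ lying in $B_{x}$, divided by $d(x)$.
Since $\Phi(a)=a+\int_{a}^{\infty}(1-1/d(x))\,dx$, Theorem \ref{thm:BHK} gives
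\begin{equation}\label{eq:integral}
\Sw(\rho\otimes\tau^{\vee})=n\int_{0}^{\infty}\bigl(\dim(\tau)-k_{x}(\tau)\bigr)\,dx
\end{equation}
for all $\tau$.

We shall twice use the following construction.
Let $D$ be a function from the levels to the positive divisors of an integer $\ell$, such that $D(y)\mid D(x)$ whenever $x<y$.
Let $D_{0}<\dots<D_{r}$ be its values, and put $D_{r+1}:=\ell$.
For $0\leq i\leq r$, choose $x_{i}\in D^{-1}(D_{i})$ close to the infimum of this set, and a representation $\sigma_{i}$ of dimension $D_{i}$.
Put
\begin{equation}\label{eq:greedy}
\tau:=\bigoplus_{i=0}^{r}\sigma_{i}^{\oplus(D_{i+1}/D_{i}-1)}.
\end{equation}
Then $\dim(\tau)=\ell-D_{0}$.
For $x$ outside a set whose measure can be made arbitrarily small, the summands with $x_{i}\leq x$ have total dimension $\ell-D(x)$.

\begin{lem}\label{lem:GL-min}
The least value of $\Sw(\rho\otimes\tau)$ over all $\tau$ of dimension $n-1$ is $\Sw(\rho\otimes\rho^{\vee})$.
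\end{lem}

\begin{proof}
If $\dim(\tau)=n-1$, then $k_{x}(\tau)\leq n/d(x)-1=k_{x}(\rho)-1$.
By \eqref{eq:integral}, we get $\Sw(\rho\otimes\tau^{\vee})\geq\Sw(\rho\otimes\rho^{\vee})$.
Now apply \eqref{eq:greedy} with $\ell=n$, $D=d$ and $\sigma_{i}\in B_{x_{i}}$.
Then $k_{x}(\tau)=k_{x}(\rho)-1$ outside a set of small measure.
As Swan exponents are integers, equality holds once this measure is small enough.
\end{proof}

\subsection{Behavior under a tame base change}

\begin{lem}\label{lem:tame}
Let $K'/K$ be a finite tame Galois extension with ramification index $e$, and let $\rho'$ be an irreducible constituent of $\rho|_{W_{K'}}$.
Define $k'_{x}$ from $\rho'$ as above.
For almost all $x$, we have $k'_{ex}(\tau|_{W_{K'}})=k_{x}(\tau)$ for every representation $\tau$ of $W_{K}$.
\end{lem}

\begin{proof}
This is a variant of \cite[7.1]{BH17}.
Let $\Sigma$ be the continuous piecewise linear function with $\Sigma(u)=u$ for large $u$ and $\Sigma'(u)=n^{-2}\dim\End_{W_{K}^{u}}(\rho)$ almost everywhere.
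Then $\Psi:=\Phi^{-1}\circ\Sigma$ is a piecewise linear homeomorphism of $[0,\infty)$ which is the identity for large $u$.
By the higher ramification theorem of \cite[Section 6]{BH17}, an irreducible $\tau$ lies in $B_{\Psi(u)}$ if and only if $\Hom_{W_{K}^{u}}(\rho,\tau)\neq0$.
In that case the characters of $\rho$ and $\tau$ are proportional on $W_{K}^{u}$, by Clifford theory.
Hence, for almost all $u$ and all $\tau$,
\[
n^{-1}\dim\Hom_{W_{K}^{u}}(\rho,\tau)=\Sigma'(u)\,d(\Psi(u))\,k_{\Psi(u)}(\tau)=\Psi'(u)\,k_{\Psi(u)}(\tau).
\]

We have $W_{K}^{u}=W_{K'}^{eu}$, and $\rho|_{W_{K'}}$ is a sum of $W_{K}$-conjugates of $\rho'$.
So the left-hand side is unchanged if $(\rho,n)$ is replaced with $(\rho',\dim\rho')$.
Putting $\Psi_{1}(u):=\Psi_{\rho'}(eu)/e$, we obtain
\[
\Psi'(u)\,k_{\Psi(u)}(\tau)=\Psi_{1}'(u)\,k'_{e\Psi_{1}(u)}(\tau|_{W_{K'}}).
\]
Taking $\tau$ with $k_{\Psi(u)}(\tau)=1$ shows that $\Psi'\geq\Psi_{1}'$ almost everywhere.
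Since $\Psi$ and $\Psi_{1}$ agree at $0$ and for large $u$, they are equal, and the assertion follows.
\end{proof}

\subsection{Obstructed levels}
Put $\delta:=\A(\rho,\rho^{*})\leq\varsigma$.
The truncated character attached to $\rho^{*}$ is $(\theta_{x}\circ c)^{-1}$, so $B_{x}(\rho^{*})=B_{x}^{*}$.
Thus $B_{x}^{*}=B_{x}$ if $x>\delta$, and $B_{x}^{*}\cap B_{x}=\emptyset$ if $x<\delta$.

\begin{defn}\label{defn:obstructed}
A level $x\in(\delta,\varsigma)$ is \textit{obstructed} if $B_{x}$ has no polarized member of dimension $d(x)$.
We write $O(\rho)$ for the set of obstructed levels and $o(\rho)$ for its measure.
\end{defn}

We also need the subset $O'(\rho)\subset O(\rho)$ of those levels $x\in(\delta,\varsigma)$ for which $B_{x}$ has no polarized member whose dimension is an odd multiple of $d(x)$.
Let $o'(\rho)$ be its measure.
Since $k_{x}(\tau\oplus\tau^{*})$ is even for $x>\delta$, the integer $k_{x}(\tau)$ is even whenever $x\in O'(\rho)$ and $\tau$ is polarized.

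The balls $B_{x}$ increase with $x$.
Hence, on each subinterval of $(\delta,\varsigma)$ on which $d$ is constant, $O(\rho)$ and $O'(\rho)$ are initial segments.

The next proposition shows that Definition \ref{defn:obstructed} agrees with the definition in the introduction.

\begin{prop}\label{prop:criterion}
Suppose that $F$ has characteristic zero.
Let $x<\varsigma$ be a level and put $d=d(x)$.
Let $M$ be $\GL_{d/2}(F)\times\GL_{d/2}(F)$ in case \textup{(S)}, where we assume that $d$ is even, and $\GL_{d}(F)$ in case \textup{(U)}.
Then $B_{x}$ has a polarized member of dimension $d$ if and only if $\theta_{x}$ is trivial on $H_{x}\cap gMg^{-1}$ for some $g\in\GL_{d}(K)$.
\end{prop}

\begin{proof}
A supercuspidal representation of $\GL_{d}(K)$ has a polarized parameter if and only if it has a non-zero $M$-invariant linear form.
For this, see \cite{JNQ08} in case (S) and \cite{Kab04,AKT04,AR05} in case (U), together with \cite{Hen10}.

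Let $Z_{0}$ be the central subgroup generated by a uniformizer of $F$.
It lies in $M$ and is cocompact in the center.
Extend $\theta_{x}$ trivially to $Z_{0}H_{x}$, and put $\Pi:=\ind_{Z_{0}H_{x}}^{\GL_{d}(K)}\theta_{x}$.
By Lemma \ref{lem:ball}, the irreducible quotients of $\Pi$ are exactly the supercuspidal representations which are trivial on $Z_{0}$ and whose parameters lie in $B_{x}$.
Since $\Pi$ is finitely generated, the Bernstein decomposition shows that it is cuspidal, hence a direct sum of such representations.
So the first condition in the statement is equivalent to $\Hom_{M}(\Pi,\C)\neq0$.
By Mackey's formula, this is equivalent to the second condition.
\end{proof}

\section{The least Swan exponent of a polarized twist}

Let $\mu(\rho)$ be the least value of $\Sw(\rho\otimes\tau)$ over the polarized representations $\tau$ of dimension $2n-\kappa$.
In this section we prove the following.

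\begin{thm}\label{thm:minimum}
We have $\mu(\rho)=\Sw(\rho\otimes\rho^{\vee})+2\Sw(R^{+}\rho)-n(n-1)w$.
\end{thm}

Until Section \ref{subsec:proof-min}, we assume that $F$ has characteristic zero and $n\geq2$.
We write $\ord$ for the order of vanishing at $X=0$ of an element of $\C(X)$.

\subsection{Operators between Gelfand--Graev representations}
Let $G'$ be $\GL_{n-1}(K)$, the split group $\SO_{2n-1}(F)$, or $\U_{2n-1}(K/F)$.
These groups have only one conjugacy class of Whittaker data.
Let $\mcG$ and $\bar{\mcG}$ be the representations compactly induced from two Whittaker data, and let
\[
T\colon\mcG\rightarrow\bar{\mcG}\otimes_{\C}\C(X)
\]
be $G'$-equivariant.
We put $\ord(T):=\inf_{\varphi\in\mcG}\ord\,(T\varphi)(1)$.

Let $\sigma$ be an irreducible tempered generic representation of $G'$.
By uniqueness of Whittaker models, there are non-zero maps $\ell_{\sigma}\colon\mcG\rightarrow\sigma$ and $\bar{\ell}_{\sigma}\colon\bar{\mcG}\rightarrow\sigma$, unique up to scalars.
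They are given by integration against the Whittaker functions of $\sigma^{\vee}$.
Thus $\bar{\ell}_{\sigma}\circ T=\Gamma(T,\sigma)\,\ell_{\sigma}$ for some $\Gamma(T,\sigma)\in\C(X)$.

\begin{lem}\label{lem:order}
We have $\ord(T)=\inf_{\sigma}\ord\Gamma(T,\sigma)$.
\end{lem}

\begin{proof}
The Laurent coefficients $T_{k}\colon\mcG\rightarrow\bar{\mcG}$ of $T$ at $X=0$ are equivariant, so $\ord(T)=\inf\{k\mid T_{k}\neq0\}$.
The map $\bar{\ell}_{\sigma}\circ T_{k}$ is $\ell_{\sigma}$ times the $k$-th Laurent coefficient of $\Gamma(T,\sigma)$.
It remains to note that $\bigcap_{\sigma}\ker\bar{\ell}_{\sigma}=0$, by the Whittaker--Plancherel formula \cite{Dlm13}.
\end{proof}

\subsection{Two Rankin--Selberg operators}

\subsubsection{The operator for $\GL_{n-1}$}
Let $\pi_{X}$ be the space $\pi\otimes\C[X^{\pm1}]$, on which $g\in\GL_{n}(K)$ acts by $X^{v_{K}(\det g)}\pi(g)$.
Substituting $X=q^{-s}$ gives $\pi\otimes|\det|_{K}^{s}$.
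Fix generic characters of the upper and lower unitriangular subgroups, and let $\lambda$ and $\bar{\lambda}$ be corresponding non-zero Whittaker functionals on $\pi$.
Let $Q$ be the group of matrices with last row $(0,\dots,0,1)$.

Since $\pi$ is supercuspidal, its Kirillov model consists exactly of the compactly supported functions \cite{GK75}.
So sending $v$ to the function $g\mapsto\lambda(\pi_{X}(g)v)$ on $\GL_{n-1}(K)$ identifies $\pi_{X}$ with $\mcG_{0}[X^{\pm1}]$, for a Gelfand--Graev representation $\mcG_{0}$ of $\GL_{n-1}(K)$.
Likewise $\bar{\lambda}$ identifies $\pi_{X}$ with $\bar{\mcG}_{0}[X^{\pm1}]$.
The identity of $\pi_{X}$ then defines an operator $T_{0}\colon\mcG_{0}\rightarrow\bar{\mcG}_{0}[X^{\pm1}]$.

The subspace $\mcG_{0}[X]$ corresponds to the $Q$-stable subspace
\[
\mcL:=\{v\in\pi_{X}\mid\lambda(\pi_{X}(g)v)\in\C[X]\text{ for all }g\in Q\},
\]
and we have $\ord(T_{0})=\inf_{v\in\mcL}\ord\bar{\lambda}(v)$.

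\subsubsection{The operator for the classical group}
Let $V=L\oplus L'$ be a split $2n$-dimensional space over $K$, with a form $\langle-,-\rangle$ which is symmetric in case (S) and Hermitian in case (U), and linear in the first variable.
Here $L$ and $L'$ are totally isotropic, with dual bases $e_{1},\dots,e_{n}$ and $e'_{1},\dots,e'_{n}$.
Let $G$ be $\SO(V)$ or $\U(V)$, respectively.
Let $P$ and $\bar{P}$ be the stabilizers of $L$ and $L'$.
They have unipotent radicals $N$ and $\bar{N}$, and common Levi subgroup $\GL(L)=\GL_{n}(K)$.
Let $G'$ be the stabilizer of $z:=e_{n}+e'_{n}$; it is $\SO_{2n-1}(F)$ or $\U_{2n-1}(K/F)$.

A vector $y$ with $\langle y,y\rangle=2$ has a non-zero component in $L'$.
The group $\GL(L)$ is transitive on $L'\smallsetminus\{0\}$, and $N$ is transitive on the vectors $y$ of this norm with a given component in $L'$.
It follows that $G=PG'$, that the product map $P\times G'\rightarrow G$ is open, and that $P\cap G'$ projects onto $Q$.
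The inverse image in $P\cap G'$ of the upper unitriangular group is a maximal unipotent subgroup of $G'$, and a generic character pulls back to a generic character.

Consider the normalized induction $I:=\Ind_{P}^{G}\pi_{X}$.
By the Kirillov model and transitivity of compact induction, $f\mapsto\lambda\circ f|_{G'}$ identifies $I$ with $\mcG_{1}[X^{\pm1}]$, for a Gelfand--Graev representation $\mcG_{1}$ of $G'$.
The subspace $\mcG_{1}[X]$ corresponds to the sections $f$ with $f(G')\subset\mcL$, which we call \textit{integral}.
Likewise $\bar{\lambda}$ identifies $\Ind_{\bar{P}}^{G}\pi_{X}$ with $\bar{\mcG}_{1}[X^{\pm1}]$.

The standard intertwining operator
\[
(Jf)(g):=\int_{\bar{N}}f(\bar{n}g)\,d\bar{n}
\]
converges absolutely for small $X\neq0$ and is rational in $X$ (\cite[IV.1]{Wal03}).
It therefore defines $T_{1}\colon\mcG_{1}\rightarrow\bar{\mcG}_{1}\otimes\C(X)$, and $\ord(T_{1})$ is the infimum of $\ord\bar{\lambda}((Jf)(1))$ over integral $f$.

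\subsubsection{The functional equations}
Under these identifications, $\ell_{\sigma}$ and $\bar{\ell}_{\sigma}$ are the Rankin--Selberg integrals of $\pi\times\sigma^{\vee}$, and the relation defining $\Gamma(T_{i},\sigma)$ is their functional equation.
The known results take the following form.
We fix additive characters of $F$ and $K$, and $\doteq$ means equality up to a factor in $\C^{\times}$.

\begin{thm}\label{thm:RS}
There are integers $C_{0}$ and $C_{1}$, independent of $\rho$ and $\sigma$, such that
\[
\Gamma(T_{0},\sigma)\doteq X^{C_{0}}\,\gamma(s+\tfrac12,\rho\otimes\phi_{\sigma}^{\vee}),
\qquad
\Gamma(T_{1},\sigma)\doteq X^{C_{1}}\,\frac{\gamma(s+\frac12,\rho\otimes\phi_{\sigma}^{\vee})}{\gamma(2s,R^{+}\rho)}.
\]
Here $X=q^{-s}$, and $\phi_{\sigma}$ is the $L$-parameter of $\sigma$, viewed as a representation of $W_{K}\times\mathrm{SL}_{2}(\C)$.
For $T_{0}$, it runs over all tempered parameters of dimension $n-1$.
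For $T_{1}$, it runs over all tempered polarized parameters of dimension $2n-\kappa$.
\end{thm}

For $T_{0}$, this is \cite{JPSS83} and the local Langlands correspondence for general linear groups.
For $T_{1}$, the numerator and the description of the parameters are given by \cite{Sou93,Sou00,Kap15,JS04} in case (S), and by \cite[Theorems 1.1 and 1.2]{CW23} and \cite{Mok15} in case (U).
The denominator is the local coefficient by which these authors normalize $J$.
It is Shahidi's factor \cite{Sha90}, which equals the Galois-theoretic one up to a root of unity by \cite{Hen10}.

These references use other coordinates: they move $\bar{P}$ to a standard parabolic subgroup, and they fix particular Weyl representatives and embeddings.
Each such change is a translation or a conjugation by a fixed element, so it multiplies $\Gamma(T_{i},\sigma)$ by a non-zero scalar and a fixed power of $X$.
We shall not need the values of $C_{0}$ and $C_{1}$.

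For any Weil--Deligne representation $\phi$, we have
\begin{equation}\label{eq:ord-gamma}
\ord\gamma(s,\phi)=\Sw(\phi)+C\dim(\phi),
\end{equation}
where $C$ depends only on the additive character.
Indeed, by multiplicativity we may assume that $\phi$ is an irreducible representation of the Weil group.
If $\phi$ is ramified, its $\gamma$-factor is its $\varepsilon$-factor and its Artin exponent is $\Sw(\phi)+\dim(\phi)$.
If $\phi$ is an unramified character, its Artin exponent is $0$ and the quotient of $L$-factors has order $1$.
In particular, Lemma \ref{lem:order} shows that $\ord(T_{0})$ and $\ord(T_{1})$ are finite.

\subsection{Comparison of the two orders}
For $\bar{n}\in\bar{N}$, put $a(\bar{n}):=\langle e_{n},\bar{n}z\rangle$.
The vector $\bar{n}z$ lies in $e_{n}+L'$ and has norm $2$, so $a(\bar{n})+a(\bar{n})^{c}=2$.
Hence $a(\bar{n})\neq0$, and $v_{K}(a(\bar{n}))$ has a finite maximum $\nu$, which does not involve $\rho$.
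In case (S) we simply have $a(\bar{n})=1$ and $\nu=0$.

\begin{prop}\label{prop:compare}
We have $\ord(T_{1})=\ord(T_{0})-n\nu$.
\end{prop}

\begin{proof}
We let $P$ act on $\pi_{X}$ through its Levi quotient.
Given $\bar{n}\in\bar{N}$, write $\bar{n}=bg'$ with $b\in P$ and $g'\in G'$, and let $m\in\GL_{n}(K)$ be the image of $b$.
For $l\in L$, the number $\langle l,\bar{n}z\rangle=\langle b^{-1}l,z\rangle$ is the last coordinate of $m^{-1}l$.
Thus $a:=a(\bar{n})$ is the bottom right entry of $m^{-1}$.
As it is non-zero, we have $m\in\bar{u}a^{-1}Q$ for a lower unitriangular matrix $\bar{u}$.
The central element $a^{-1}$ acts on $\pi_{X}$ by a scalar times $X^{-nv_{K}(a)}$, and $\bar{u}$ multiplies $\bar{\lambda}$ by a scalar.
Since $\mcL$ is $Q$-stable, we obtain
\begin{equation}\label{eq:lattice}
\min\{\ord\bar{\lambda}(v)\mid v\in\pi_{X}(b)\mcL\}=\ord(T_{0})-n\,v_{K}(a(\bar{n})).
\end{equation}

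Let $f$ be integral.
Then $f(\bar{n})\in\pi_{X}(b)\mcL$, so $\ord\bar{\lambda}(f(\bar{n}))\geq\ord(T_{0})-n\nu$ for all $\bar{n}$.
Take a compact open subgroup $M_{1}$ of $\GL_{n}(K)$ fixing $f$, and exhaust $\bar{N}$ by compact open subgroups normalized by $M_{1}$.
The integrals of $f$ over these subgroups are Laurent polynomials with coefficients in the finite-dimensional space $\pi^{M_{1}}$.
They converge to $(Jf)(1)$ uniformly on every sufficiently small circle around $X=0$.
By Cauchy's formula, their coefficients converge to the Laurent coefficients of $(Jf)(1)$.
Applying $\bar{\lambda}$, we get $\ord(T_{1})\geq\ord(T_{0})-n\nu$.

Conversely, choose $\bar{n}_{0}=b_{0}g'_{0}$ with $v_{K}(a(\bar{n}_{0}))=\nu$, and choose $v\in\pi_{X}(b_{0})\mcL$ attaining the minimum in \eqref{eq:lattice}.
Let $P_{1}$ be a compact open subgroup of $P$ fixing $v$.
Since $P_{1}b_{0}G'$ is open in $G$, it contains a compact open neighborhood $\Omega$ of $\bar{n}_{0}$ in $\bar{N}$.
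Let $f\in I$ be the section supported on $P\Omega$ which is equal to $v$ on $\Omega$.

We check that $f$ is integral.
Let $g'=b\bar{n}\in G'$ with $b\in P$ and $\bar{n}\in\Omega$, and write $\bar{n}\in b_{1}b_{0}G'$ with $b_{1}\in P_{1}$.
Then $bb_{1}b_{0}\in P\cap G'$, and $f(g')$ is a scalar multiple of
\[
\pi_{X}(b)v=\pi_{X}(bb_{1})v\in\pi_{X}(bb_{1}b_{0})\mcL=\mcL.
\]
As $(Jf)(1)=\mathrm{vol}(\Omega)\,v$, this proves the opposite inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:minimum}}\label{subsec:proof-min}
Suppose first that $F$ has characteristic zero and $n\geq2$.
Swan exponents do not see the $\mathrm{SL}_{2}(\C)$-part of a parameter, nor unramified twists of its constituents.
Hence Lemma \ref{lem:order}, Theorem \ref{thm:RS}, \eqref{eq:ord-gamma} and Lemma \ref{lem:GL-min} give
\[
\ord(T_{0})=\Sw(\rho\otimes\rho^{\vee})+C'_{0},
\qquad
\ord(T_{1})=\mu(\rho)-2\Sw(R^{+}\rho)+C'_{1},
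\]
where the constants are the same for all $\rho$ of dimension $n$.
By Proposition \ref{prop:compare}, the number
\[
\mu(\rho)-\Sw(\rho\otimes\rho^{\vee})-2\Sw(R^{+}\rho)
\]
is therefore independent of $\rho$.
We evaluate it at a tame irreducible $\rho$ of dimension $n$.
The first two terms vanish.
In case (S), so does the third.
In case (U), $R^{+}\rho$ agrees on wild inertia with the sum of $\binom{n+1}{2}$ trivial characters and $\binom{n}{2}$ copies of $\omega_{K/F}$.
In both cases the number is $-n(n-1)w$, as claimed.

Suppose that $n=1$.
In case (S), both sides are zero.
In case (U), the characters $\rho\tau$ run over all extensions to $K^{\times}$ of $R^{+}\rho=\rho|_{F^{\times}}$.
Since $U_{K}^{i+1}\cap F^{\times}=U_{F}^{\lfloor i/2\rfloor+1}$, the least Swan exponent of such an extension is $2\Sw(R^{+}\rho)$.

Finally, suppose that $F$ has characteristic $p$.
In the definition of $\mu(\rho)$, we may restrict to those $\tau$ whose constituents have slope at most $\varsigma$.
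Indeed, replacing the other constituents with a trivial representation of the same total dimension keeps $\tau$ polarized and does not increase $\Sw(\rho\otimes\tau)$.
Thus, for large $l$, the assertion involves only the filtered group $W_{F}/W_{F}^{l}$ and its subgroup $W_{K}/W_{F}^{l}$.
By Deligne \cite{Del84}, this filtered group is isomorphic to the corresponding group for a local field of characteristic zero.
\qed

\section{Main results}

\subsection{Lower and upper bounds}
For a level $x$, we put
\[
b(x):=k_{x}(\rho\oplus\rho^{*})-1=
\begin{cases}
n/d(x)-1&\text{if $x<\delta$,}\\
2n/d(x)-1&\text{if $x>\delta$.}
\end{cases}
\]
By Theorem \ref{thm:minimum}, \eqref{eq:sum} and \eqref{eq:Delta}, we have
\[
\Delta(\rho)=\mu(\rho)-\Sw\bigl(\rho\otimes(\rho\oplus\rho^{*})^{\vee}\bigr)+(\kappa-1)n\varsigma.
\]
Substituting \eqref{eq:integral}, we get
\begin{equation}\label{eq:variational}
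\frac{\Delta(\rho)}{n}=\min_{\tau}\left(\int_{0}^{\varsigma}\bigl(b(x)-k_{x}(\tau)\bigr)\,dx+\int_{\varsigma}^{\infty}\bigl(\dim(\tau)-k_{x}(\tau)\bigr)\,dx\right),
\end{equation}
where $\tau$ runs over the polarized representations of dimension $2n-\kappa$.

\begin{prop}\label{prop:bounds}
\begin{enumerate}
\item
We have $\Delta(\rho)\geq n\cdot o'(\rho)$.
If equality holds, there is a polarized $\tau$ such that $k_{x}(\tau)=b(x)$ for almost all $x\in(0,\varsigma)\smallsetminus O'(\rho)$.
\item
If $n$ is a power of $2$, then $\Delta(\rho)\leq n\cdot o(\rho)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1)
Let $\tau$ be polarized of dimension $2n-\kappa<2n$.
For $x>\delta$, we have $k_{x}(\tau)<2n/d(x)$.
For $x<\delta$, the disjoint balls $B_{x}$ and $B_{x}^{*}$ contribute equally to $\dim(\tau)$, so $k_{x}(\tau)<n/d(x)$.
Thus $k_{x}(\tau)\leq b(x)$ for all $x$.
If $x\in O'(\rho)$, then $k_{x}(\tau)$ is even and $b(x)$ is odd, so $k_{x}(\tau)\leq b(x)-1$.
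The second integral in \eqref{eq:variational} is non-negative, and both assertions follow.

(2)
Put $D(x):=d(x)$ if $B_{x}$ has a polarized member of dimension $d(x)$, and $D(x):=2d(x)$ otherwise.
In either case there is a polarized representation of dimension $D(x)$ whose constituents lie in $B_{x}\cup B_{x}^{*}$.
(In the second case, take $\sigma\oplus\sigma^{*}$ with $\sigma\in B_{x}$ of dimension $d(x)$.)

Let $x<y$.
If $d(y)<d(x)$, then $D(y)\leq2d(y)\leq d(x)\leq D(x)$.
If $d(y)=d(x)$, then $D(y)\leq D(x)$ because $B_{x}\subset B_{y}$.
Since all these numbers are powers of $2$, we get $D(y)\mid D(x)\mid2n$.
Moreover $D(x)=\kappa$ for $x>\varsigma$, and $D(x)=2d(x)$ for $x<\delta$.

We apply \eqref{eq:greedy} with $\ell=2n$, taking for $\sigma_{i}$ the polarized representation just described at the level $x_{i}$.
We obtain a polarized $\tau$ of dimension $2n-\kappa$.
For $x$ outside a set of arbitrarily small measure, the constituents of $\tau$ in $B_{x}\cup B_{x}^{*}$ have total dimension at least $2n-D(x)$.
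For such $x$, this means that
\[
k_{x}(\tau)\geq
\begin{cases}
b(x)&\text{if $x<\varsigma$ and $x\notin O(\rho)$,}\\
b(x)-1&\text{if $x\in O(\rho)$,}\\
\dim(\tau)&\text{if $x>\varsigma$.}
\end{cases}
\]
The integrands in \eqref{eq:variational} are at most $2n$, so the assertion follows.
\end{proof}

\subsection{The exact formula}\label{subsec:proof}
We now close the gap between the two bounds.

\begin{thm}\label{thm:main}
Suppose that $p=2$.
In both cases \textup{(S)} and \textup{(U)}, every irreducible $n$-dimensional representation $\rho$ of $W_{K}$ satisfies
\[
\Delta(\rho)=n\cdot o(\rho)=n\cdot o'(\rho).
\]
\end{thm}

\begin{proof}
We first show that $\Delta(\rho)=n\cdot o'(\rho)$.
After an unramified twist, which changes neither side, $\rho$ has finite image.
Fix $\epsilon>0$, and put $S:=(\delta,\varsigma)\smallsetminus O'(\rho)$.
For each level $x\in S$, there is an irreducible polarized $\sigma$ with $k_{x}(\sigma)$ odd.
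The same $\sigma$ works for every $y>x$ with $d(y)=d(x)$.
So there are irreducible polarized $\sigma_{1},\dots,\sigma_{r}$ and a set $Z$ of measure less than $\epsilon$ such that, for each $x\in S\smallsetminus Z$, some $k_{x}(\sigma_{i})$ is odd.
Each $\sigma_{i}$ has finite image, because $\sigma_{i}\cong\sigma_{i}^{*}$ forces $\det\sigma_{i}$ to have finite order.

Take a finite Galois extension $E/F$ containing $K$ such that $\rho$ and all $\sigma_{i}$ are trivial on $W_{E}$.
Let $F'/F$ be its maximal tame subextension, with ramification index $e$, and put $K':=KF'$.
In case (U), $K/F$ is wild, so $K'/F'$ is again ramified quadratic.
Thus the definitions of Section \ref{subsec:polarized} apply to $K'/F'$.
Restriction commutes with $R^{\pm}$ and $*$, preserves polarized representations, and multiplies Swan exponents by $e$.
The group $\mathrm{Gal}(E/K')$ is a $2$-group.
Hence all irreducible constituents of $\rho|_{W_{K'}}$ and of the $\sigma_{i}|_{W_{K'}}$ have dimension a power of $2$.

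Let $\rho'$ be an irreducible constituent of $\rho|_{W_{K'}}$; it has slope $e\varsigma$.
All constituents are conjugate under $W_{K}$, which normalizes $W_{F'}$ and $W_{K'}$, so they have the same value of $\Delta$.
By additivity and Proposition \ref{prop:bounds} (2), we get
\begin{equation}\label{eq:descent}
e\cdot\frac{\Delta(\rho)}{n}=\frac{\Delta(\rho')}{\dim(\rho')}\leq o(\rho').
\end{equation}

We claim that almost every $x$ with $ex\in O(\rho')$ lies in $O'(\rho)\cup Z$.
The ball $B_{ex}(\rho')$ is $*$-stable, so it contains the constituent $(\rho')^{*}$ of $\rho^{*}|_{W_{K'}}$.
By Lemma \ref{lem:tame}, we have $k_{x}(\rho^{*})>0$, and hence $\delta<x<\varsigma$.
Suppose that $x\in S\smallsetminus Z$.
By the same lemma, $k'_{ex}(\sigma_{i}|_{W_{K'}})$ is odd for some $i$.
As $\sigma_{i}|_{W_{K'}}$ is polarized, it has an irreducible polarized constituent $\sigma'$ with $k'_{ex}(\sigma')$ odd.
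This odd number divides $\dim(\sigma')$, which is a power of $2$, so it equals $1$.
This contradicts $ex\in O(\rho')$ and proves the claim.

Hence $o(\rho')\leq e\,(o'(\rho)+\epsilon)$.
As $\epsilon$ is arbitrary, \eqref{eq:descent} gives $\Delta(\rho)\leq n\cdot o'(\rho)$.
By Proposition \ref{prop:bounds} (1), equality holds.

It remains to show that $o(\rho)=o'(\rho)$.
Let $x\in S$ be a level, and let $Y_{x}$ be the set of levels $y\in(x,\varsigma)$ with $d(y)=d(x)$.
Choose $\rho_{1}\in B_{x}$ of dimension $d(x)$.
For $y\in Y_{x}$, we have $B_{y}(\rho_{1})=B_{y}(\rho)$; this ball is $*$-stable, and $y\notin O'(\rho_{1})$.
By the first part of the proof, equality holds in Proposition \ref{prop:bounds} (1) for $\rho_{1}$.
So there is a polarized $\tau$ with
\[
k_{y}(\tau)=2\dim(\rho_{1})/d(y)-1=1
\]
for almost all $y\in Y_{x}$.
For such $y$, exactly one constituent of $\tau$ lies in $B_{y}$.
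It is polarized of dimension $d(y)$, so $y\notin O(\rho)$.
Countably many of the sets $Y_{x}$ cover $S$ up to a null set.
Hence $O(\rho)\smallsetminus O'(\rho)$ is a null set.
\end{proof}

In view of Proposition \ref{prop:criterion}, case (U) is Theorem \ref{thm:intro-Asai}, and case (S) is the first formula of Theorem \ref{thm:intro-main}.
The other two formulas follow from \eqref{eq:sum}, since \eqref{eq:integral} gives
\begin{equation}\label{eq:square}
\Sw(\rho\otimes\rho^{c})=n\Sw(\rho)-n^{2}\int_{\delta}^{\varsigma}\frac{dx}{d(x)}.
\end{equation}

By additivity of $\Delta$, we also obtain \cite[Conjecture 3.1]{HO24} in a refined form.

\begin{cor}\label{cor:HO}
Suppose that $p=2$.
Every representation $\rho$ of $W_{F}$, irreducible or not, satisfies $\Sw(\Sym^{2}\rho)-\Sw(\wedge^{2}\rho)\leq\Sw(\rho)$.
Equality holds if and only if $o(\rho_{i})=0$ for every irreducible constituent $\rho_{i}$ of $\rho$.
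\end{cor}

\section{Application to the local Langlands correspondence}\label{sec:LLC}

In this section, $F$ is a finite extension of $\Q_{2}$.

\subsection{Carayol representations}
We work in case (S).
Suppose that $n$ is even and that $m:=\Sw(\rho)$ is prime to $n$; for $m=1$, the representation $\pi$ is simple supercuspidal.
Put $h:=(m+1)/2$.

We recall the shape of $\theta$ in this situation (\cite{Car84,BK93}).
The field $E=F[\beta]$ is totally ramified of degree $n$, and $v_{E}(\beta)=-m$.
We identify $\GL_{n}(F)$ with $\Aut_{F}(E)$, so that $\mfa$ is the order attached to the chain of fractional ideals of $E$.
Let $\mfP$ be its radical, and put $U^{i}:=1+\mfP^{i}$.
Let $\psi$ be an additive character of $F$ which is trivial on the maximal ideal but not on the integers.
The simple characters attached to $\beta$ are the characters of $H^{1}=U_{E}^{1}U^{h}$ which extend
\[
\psi_{\beta}\colon U^{h}\rightarrow\C^{\times};\quad1+y\mapsto\psi(\Tr(\beta y)).
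\]
The intertwining set of $\psi_{\beta}$ is $E^{\times}U^{h}$, and it normalizes each of these characters.

Let $T^{n}+a_{1}T^{n-1}+\dots+a_{n}$ be the characteristic polynomial of $\beta$, and put
\[
j:=\max_{i\text{ odd}}\bigl(-n\,v_{F}(a_{i})-(i-1)m\bigr).
\]
This is either an even integer less than $m$, or $-\infty$.

\begin{prop}\label{prop:Carayol}
\begin{enumerate}
\item
If $j>m/2$, then $\Sw(\wedge^{2}\rho)=(\frac{n}{2}-1)m+\frac{j}{2}$.
\item
If $j<m/2$, then we may choose $\beta$ so that $a_{i}=0$ for all odd $i$.
For such a choice, put $E_{0}:=F[\beta^{2}]$, and let $l\geq0$ be the least integer such that $\theta$ is trivial on $U_{E_{0}}^{l+1}$.
Then $\Sw(\wedge^{2}\rho)=(\frac{n}{2}-1)m+l$.
\item
The character $\theta$ occurs in a supercuspidal representation with symplectic parameter if and only if we are in case \textup{(2)} with $l=0$.
In that case $\Sw(\Sym^{2}\rho)=nm/2$.
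\end{enumerate}
\end{prop}

\begin{proof}
We have $d(x)=n$ for all $x<\varsigma$.
Suppose that $\sigma$ is an irreducible symplectic representation of dimension $n$ such that $t:=n\A(\rho,\sigma)$ is an even integer less than $m$.
We claim that no irreducible symplectic $\sigma'$ of dimension $n$ is closer to $\rho$.
Otherwise $n\A(\sigma,\sigma')=t>0$, so $\sigma\otimes\sigma'$ has no inertia invariants.
By Theorem \ref{thm:BHK}, its Artin exponent is $n^{2}+(n-1)m+t$, which is odd.
But $\sigma\otimes\sigma'$ is orthogonal with trivial determinant, so its Artin exponent is even by Serre's theorem \cite{Ser71}.
This proves the claim.

It follows that $o(\rho)=t/n-\delta$.
By \eqref{eq:square}, we have $\Sw(\rho\otimes\rho)=(n-1)m+n\delta$.
So Theorem \ref{thm:main} gives
\[
2\Sw(\wedge^{2}\rho)=(n-2)m+t.
\]
All the assertions will follow once we find $\sigma$ with $t=j$ in case (1) and with $t=2l$ in case (2).

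Suppose first that $a_{i}=0$ for all odd $i$.
Then $E=E_{0}\oplus\beta E_{0}$.
Let $M$ be the group of elements which preserve both summands.
As $v_{E}(\beta)$ is odd, the two projections lie in $\mfa$, whence $H^{1}\cap M=U_{E_{0}}^{1}(U^{h}\cap M)$.
As $\beta$ interchanges the summands, $\psi_{\beta}$ is trivial on $U^{h}\cap M$.
In particular, $2l<h$.
Choose a character $\eta$ of $U_{E}^{1}/U_{E}^{2l+1}$ which agrees with $\theta$ on $U_{E_{0}}^{1}$, and view it as a character of $H^{1}/U^{h}$.
The simple character $\theta\eta^{-1}$ is trivial on $H^{1}\cap M$.
By Proposition \ref{prop:criterion}, applied with $x<1/n$, it occurs in a supercuspidal representation with a symplectic parameter $\sigma$.
The characters $\theta$ and $\theta\eta^{-1}$ agree on $H^{2l+1}$.
If $l>0$, they differ on $H^{2l}$.
They are not conjugate there either, because a conjugating element would intertwine $\psi_{\beta}$ and so normalize $\theta$.
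Hence $t=2l$.

In general, let $\beta_{0}\in\End_{F}(E)$ agree with $\beta$ on $1,\beta,\dots,\beta^{n-2}$ and send $\beta^{n-1}$ to $-\sum_{i\text{ even}}a_{i}\beta^{n-i}$.
Its characteristic polynomial is the even part of that of $\beta$, and $\beta_{0}-\beta\in\mfP^{-j}$.
If $j<m/2$, then $\beta_{0}$ defines the same group $H^{1}$ and the same simple characters as $\beta$.
This finishes case (2).

Suppose that $j>m/2$.
By the construction above, some simple character attached to $\beta_{0}$ occurs in a supercuspidal representation with a symplectic parameter $\sigma$.
The characters $\psi_{\beta}$ and $\psi_{\beta_{0}}$ agree on $U^{j+1}$.
If they were conjugate on $U^{j}$, then $\beta+\mfP^{1-j}$ would contain a conjugate of $\beta_{0}$.
Expand the principal $i\times i$ minors in a basis adapted to $\mfa$.
We see that changing $\beta$ by an element of $\mfP^{1-j}$ changes $a_{i}$ by an element $y$ with $n\,v_{F}(y)\geq1-j-(i-1)m$.
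This would apply to $y=-a_{i}$ for every odd $i$, contrary to the definition of $j$.
Hence $t=j$.
\end{proof}

\begin{rem}
For odd $p$, the values $\Sw(\Sym^{2}\rho)=nm/2$ and $\Sw(\wedge^{2}\rho)=(n/2-1)m$ hold for all self-dual $\rho$ of this kind (\cite[Corollary 2.4]{HO24}).
By Proposition \ref{prop:Carayol}, for $p=2$ they hold exactly when $\rho$ has the same simple character as an irreducible symplectic representation of dimension $n$.
\end{rem}

\subsection{Formal degrees of classical groups}
Let $\phi$ be an $L$-parameter of a symplectic or special orthogonal group (case (S)), or of a unitary group attached to a ramified extension $K/F$ (case (U)).
Let $\rho=\bigoplus_{i}\rho_{i}$ be the associated representation of $W_{K}$, with each $\rho_{i}$ irreducible of dimension $n_{i}$, and put $n:=\dim(\rho)$.
On $W_{F}$, the representation $\Ad\circ\phi$ is $R^{+}\rho$ for $\Sp_{2r}$, $\SO_{2r}$ and $\U_{2r}$, and it is $R^{-}\rho$ for $\SO_{2r+1}$ and $\U_{2r+1}$.
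By \eqref{eq:sum}, \eqref{eq:Delta} and Theorem \ref{thm:main}, we obtain the following.

\begin{cor}\label{cor:adjoint}
With the sign chosen as above, we have
\[
2\Sw(\Ad\circ\phi)=\sum_{i,j}\Sw(\rho_{i}\otimes\rho_{j}^{c})+n^{2}w\pm\Bigl(\sum_{i}n_{i}\,o(\rho_{i})-(\kappa-1)\Sw(\rho)-nw\Bigr).
\]
\end{cor}

By Theorem \ref{thm:BHK} and Proposition \ref{prop:criterion}, the right-hand side is expressed through the simple characters attached to the $\rho_{i}$.
The formal degree conjecture of Hiraga--Ichino--Ikeda \cite{HII08} is known for these groups, at least in the quasi-split case (\cite{ILM17,BP21,BP25}).
It expresses the formal degree of a discrete series representation with parameter $\phi$ as $q^{\Sw(\Ad\circ\phi)/2}$ times a factor which involves only the dimension of the group, the component group data, and the inertia invariants of $\Ad\circ\phi$.
Corollary \ref{cor:adjoint} therefore determines the wild part of these formal degrees over every $2$-adic field.

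\appendix
\section{A basic fact on truncated simple characters}

The following lemma is implicit in \cite{BK93}.
We include a proof since we need this precise statement.

\begin{lem}\label{lem:ball}
Let $x<\varsigma$ be a level, and put $d=d(x)$.
An irreducible smooth representation $\pi'$ of $\GL_{d}(K)$ contains $\theta_{x}$ if and only if it is supercuspidal with parameter in $B_{x}$.
In particular, $B_{x}$ has members of dimension $d$.
\end{lem}

\begin{proof}
If $\pi'$ is supercuspidal with parameter in $B_{x}$, then the truncation of its simple character at $x$ is already realized in $\GL_{d}(K)$, so it is conjugate to $\theta_{x}$.

Conversely, suppose that $\pi'$ contains $\theta_{x}\in\mcC(\mfa,t,\gamma)$, where now $[\mfa,m,t,\gamma]$ denotes a simple stratum in $\mathrm{M}_{d}(K)$ with $[K[\gamma]:K]=d$.
Suppose that $t\geq1$, and extend $\theta_{x}$ to $\vartheta\in\mcC(\mfa,t-1,\gamma)$.
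The quotient $H^{t}(\gamma,\mfa)/H^{t+1}(\gamma,\mfa)$ embeds in $\mfP^{t}/\mfP^{t+1}$, where $\mfP$ is the radical of $\mfa$.
So $\pi'$ contains $\vartheta\psi_{b}$ for some $b\in\mfP^{-t}$.
The centralizer of $\gamma$ is a field, so the derived stratum of $[\mfa,m,t-1,\gamma+b]$ is scalar.
By \cite[(2.2.8)]{BK93}, the stratum $[\mfa,m,t-1,\gamma+b]$ is equivalent to a simple stratum $[\mfa,m,t-1,\gamma']$, again with $[K[\gamma']:K]=d$.
By \cite[(3.3.18), (3.3.20)]{BK93}, we have $\vartheta\psi_{b}\in\mcC(\mfa,t-1,\gamma')$.

Repeating this step, we find in $\pi'$ a simple character $\theta'\in\mcC(\mfa,0,\beta')$ which extends $\theta_{x}$, with $[K[\beta']:K]=d$.
Since $K[\beta']$ is a maximal subfield, $\pi'$ contains a maximal simple type.
So it is supercuspidal by \cite[(6.2.2)]{BK93}, and its parameter lies in $B_{x}$ by construction.

For the last assertion, take any irreducible quotient of the finitely generated representation $\ind_{H_{x}}^{\GL_{d}(K)}\theta_{x}$.
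\end{proof}

\end{document}
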